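\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[left=1.1in,right=1.1in,top=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\ve}{\varepsilon}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Classification of ancient bubble towers]{Classification and forward behavior of ancient bubble towers in the energy-critical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the backward asymptotics of every positive ancient solution with bounded energy of the energy-critical heat equation in $\Rn$, $n\ge7$, without any symmetry assumption. Such a solution consists of bubble towers at finitely many points and at most one bubble which does not concentrate. All positions and heights of the towers occur, and they occur for eternal solutions.
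\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
We study positive solutions of
\begin{equation}\label{eq}
u_t=\Delta u+|u|^{p-1}u\quad\text{in }\Rn\times I,\qquad p=\frac{n+2}{n-2},\quad n\ge7 .
\end{equation}
Solutions are always taken in the energy class: $u\in C(I;\dot H^1(\Rn))$, and $u\in L^{2p}(\Rn\times I')$ for compact $I'\subset I$. A solution is \emph{ancient} if $I\supset(-\infty,0]$ and \emph{eternal} if $I=\mathbb R$. The energy
\[
J(u)=\int_{\Rn}\frac12|\nabla u|^2-\frac1{p+1}|u|^{p+1}
\]
satisfies $\frac d{dt}J(u)=-\int u_t^2$. The positive steady states are the Aubin--Talenti bubbles
\[
U_{\mu,\xi}(x)=\mu^{-\frac{n-2}2}U\Big(\frac{x-\xi}\mu\Big),\qquad U(y)=[n(n-2)]^{\frac{n-2}4}(1+|y|^2)^{-\frac{n-2}2}.
\]
Ancient solutions near one bubble were classified by Collot, Merle and Rapha\"el.

\begin{theorem}[\cite{CMR}]
Up to symmetries, an ancient solution which stays sufficiently close in $\dot H^1$ to the family $\{U_{\mu,\xi}\}$ for $t\le0$ is $U$ or one of two positive radial solutions $Q^\pm$. The solution $Q^+$ blows up in finite time, while $Q^-$ is eternal and tends to $0$ as $t\to+\infty$.
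\end{theorem}

Sun, Wei and Zhang found ancient solutions with many bubbles by inner-outer gluing. Put
\[
\alpha_j=\frac12\Big(\frac{n-2}{n-6}\Big)^j-\frac12 .
\]

\begin{theorem}[\cite{SWZ}]\label{thm:SWZ}
For each $k\ge2$ there is a positive radial ancient solution such that, as $t\to-\infty$,
\[
u=(1+O(|t|^{-\epsilon}))\sum_{j=0}^{k-1}U_{\mu_j(t),0},\qquad \Big\|u-\sum_{j=0}^{k-1}U_{\mu_j(t),0}\Big\|_{H^1}=O(|t|^{-\epsilon}),
\]
where $\mu_j=\beta_j|t|^{-\alpha_j}(1+O(|t|^{-\epsilon}))$ and $\epsilon,\beta_j>0$.
\end{theorem}

They asked whether their solution is eternal or blows up later. Ancient towers are also known for the Yamabe flow \cite{DPS} and the fractional heat equation \cite{CWWY}.

More is known as $t\to+\infty$. Radial towers with alternating signs were built by del Pino, Musso and Wei \cite{DMW}. Kim and Merle \cite{KM1} showed, on the basis of the soliton resolution proved in \cite{A1}, that they describe all $\dot H^1$-bounded radial solutions. See \cite{JK,K} for $n\le6$. Without symmetry, bubble decompositions were obtained by Ishiwata \cite{I} and Aryan \cite{A2}. Kim and Merle \cite{KM2} determined the rates in several non-radial regimes, assuming that along a sequence of times the scales are bounded and the centers converge to distinct points. This assumption excludes towers and collisions.

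Our aim is to find all possible backward profiles of positive ancient solutions with bounded energy, and to follow the solutions forward in time. A \emph{configuration} $\cC$ consists of $m\ge0$ distinct points $q_1,\dots,q_m\in\Rn$ and integers $k_1,\dots,k_m\ge1$. Below, $1\le l\le m$ and $1\le j\le k_l$. With $c_*>0$ given by \eqref{cstar}, define
\begin{gather*}
\beta_{l,0}=1+|q_l|^2,\qquad \beta_{l,j}=\Big(\frac{\alpha_j}{c_*}\Big)^{\frac2{n-6}}\beta_{l,j-1}^{\frac{n-2}{n-6}},\qquad
\alpha_j'=\frac{n-2}{2(n-4)}\Big(\frac{n-2}{n-6}\Big)^{j-1}-\frac12,\\
W_\cC(\cdot,t)=U+\sum_{l,j}U_{\beta_{l,j}|t|^{-\alpha_j},\,q_l}.
\end{gather*}
We consider two kinds of behavior as $t\to-\infty$, where $\epsilon$ is some positive constant.
\begin{itemize}
\item[(A)] $u=(1+O(|t|^{-\epsilon}))W_\cC$ uniformly in $\Rn$, and $\|u-W_\cC\|_{H^1}=O(|t|^{-\epsilon})$.
\item[(B)] $m\ge2$, and $\|u-\sum_{l,j}U_{\mu_{l,j}(t),q_l}\|_{\dot H^1}=O(|t|^{-\epsilon})$ with $\mu_{l,j}(t)\approx|t|^{-\alpha_j'}$.
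\end{itemize}

\begin{theorem}\label{thm:main}
Let $n\ge7$.
\begin{enumerate}
\item Let $u\ge0$ be a nonzero ancient solution of \eqref{eq} with $\sup_{t\le0}J(u(t))<\infty$. After a translation and a scaling, $u$ satisfies {\rm(A)} or {\rm(B)} for some configuration.
\item For every configuration there are three smooth positive ancient solutions $u^-,u^0,u^+$ satisfying {\rm(A)}, such that
\begin{itemize}
\item $u^-$ is eternal and tends to $0$ in $\dot H^1$ as $t\to+\infty$;
\item $u^0$ is eternal and tends to a bubble in $\dot H^1$ as $t\to+\infty$;
\item $u^+$ blows up in finite time.
\end{itemize}
If $m=1$ and $q_1=0$, they can be taken radial.
\item For every configuration with $m\ge2$ there is a smooth positive eternal solution which satisfies {\rm(B)} and tends to $0$ in $\dot H^1$ as $t\to+\infty$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:SWZ} is contained in the case $m=1$, $q_1=0$ of part (2). That case also shows that both alternatives in the question of \cite{SWZ} occur with the same backward profile. The blow-up of $u^+$ is of type I by Wang and Wei \cite{WW}. Generic configurations give positive eternal solutions with no symmetry. We do not address uniqueness, or the leading constants in (B). The exponents $\alpha_1=\frac2{n-6}$ and $\alpha_1'=\frac1{n-4}$ also appear for sign-changing forward solutions in \cite{KM2}, and the second appears for bounded domains in \cite{CDM}.

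The proof gives a forward result as well. Kim and Merle \cite{KM2} obtained its conclusion under the assumption recalled above, and left the general case open.

\begin{theorem}\label{thm:forward}
Let $n\ge7$. Every nonnegative solution of \eqref{eq} on $[0,\infty)$ converges in $\dot H^1$, as $t\to+\infty$, to $0$ or to a single bubble $U_{\mu,\xi}$.
\end{theorem}

\subsection{Sketch of the proof}
Write $u=\sum_iU_{\mu_i,\xi_i}+g$ and set
\begin{equation}\label{def:eps}
d_{ij}^2=\mu_i^2+\mu_j^2+|\xi_i-\xi_j|^2,\qquad \ve_{ij}=\frac{\mu_i\mu_j}{d_{ij}^2},\qquad \Phi=\sum_{i<j}\ve_{ij}^{1/2}.
\end{equation}
The $\ve_{ij}$ are, up to a power, Bahri's interaction parameters \cite{B}. The main new step is a monotonicity formula: after a small correction of the scales, $e^{-CJ(u)}\Phi$ is nondecreasing as long as $g$ and $\Phi$ are small. It uses that all bubbles have the same sign, and it requires no information on their relative positions or sizes. The exponent $\frac12$ is much smaller than the exponent $\frac{n-2}2$ in the interaction energy. As a result, the derivative of $\Phi$ controls the error of the plain sum of bubbles, and no corrected profile is needed.

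The formula traps an ancient solution near a sum of bubbles as $t\to-\infty$, and reduces the dynamics to ordinary differential equations with integrable errors. For existence, we start at a time $T\ll0$, choose the initial scales and unstable modes by a fixed point theorem, and let $T\to-\infty$. The unstable modes can be prescribed at $t=0$. We use them to make the concentrated bubbles dissipate and to decide the fate of the remaining one.

Several tools come from earlier work. The control of $g$ in $L^2_t\dot H^2$ by energy dissipation, and the corrected modulation equation for the scales, follow \cite{CMR,KM1,KM2}. Topological shooting for unstable modes follows \cite{CMM}. The superposition of profiles in Lemma \ref{lem:exit} is in the manner of \cite{BG}.

Section \ref{sec:ansatz} sets up the ansatz. Section \ref{sec:orth} derives the equations for the parameters, and Section \ref{sec:mono} proves the monotonicity formula. Section \ref{sec:class} contains the proofs of Theorems \ref{thm:main}(1) and \ref{thm:forward}. The solutions are constructed in Section \ref{sec:fixed}. Interaction integrals and the pointwise bound in (A) are treated in the appendices.

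\subsection{Notations}
We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ if also $b\lesssim a$. Constants may depend on $n$, on the number $k$ of bubbles, and on the configuration once it is fixed. The constant $\epsilon>0$ may decrease from line to line. We put
\[
D=\tfrac{n-2}2\ge\tfrac52,\qquad f(u)=|u|^{p-1}u,\qquad \la y\ra=(1+|y|^2)^{1/2},\qquad \|v\|=\|\nabla v\|_{L^2}.
\]
The $L^q(\Rn)$ norm is $\|\cdot\|_q$, and $\la v,w\ra=\int vw$. For a function $\phi$ on $\Rn$, let $\phi_{\mu,\xi}=\mu^{-D}\phi((\cdot-\xi)/\mu)$. We abbreviate $U_i=U_{\mu_i,\xi_i}$, and likewise for the functions $Y,Z^\gamma,K^\gamma$ below. Finally,
\begin{equation}\label{cstar}
Z^0=DU+y\cdot\nabla U,\qquad Z^\gamma=\partial_\gamma U\quad(1\le\gamma\le n),\qquad c_*=\frac{D\,U(0)\int U^p}{\|Z^0\|_2^2}.
\end{equation}

\section{The ansatz and the linearized operator}\label{sec:ansatz}

\subsection{Standard facts}
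Since $n\ge7$, we have $1<p<2$, $U\in L^{2n/(n+2)}$ and $\la y\ra^{1-n}\in L^{2n/(n+4)}$. The H\"older and Sobolev inequalities give
\begin{equation}\label{sob}
\int|v|U_{\mu,\xi}\lesssim\mu^2\|v\|,\quad \int|v|(\la y\ra^{1-n})_{\mu,\xi}\lesssim\mu^3\|\Delta v\|_2,\quad \||v|^p\|_2\lesssim\|v\|^{p-1}\|\Delta v\|_2 .
\end{equation}
By the last inequality and the energy estimate for the heat equation, on any interval $[t_1,t_2]$,
\[
\sup_t\|v\|+\|v\|_{L^{2p}_{x,t}}+\|v_t\|_{L^2_{x,t}}\lesssim\|v(t_1)\|+\|v_t-\Delta v\|_{L^2_{x,t}} .
\]
Since $f:L^{2p}\to L^2$ is Lipschitz on bounded sets, the usual arguments give the following.
\begin{itemize}
\item The Cauchy problem is locally well posed in $\dot H^1$. A solution continues while its $L^{2p}_{x,t}$ norm is finite. Small data give global solutions with $\sup_t\|u\|+\|u\|_{L^{2p}_{x,t}}\lesssim\|u(0)\|$.
\item (Stability.) Let $\|\tilde u\|_{L^{2p}_{x,t}}\le M$ on $[t_1,t_2]$, and let $\theta=\|u(t_1)-\tilde u(t_1)\|+\|\tilde u_t-\Delta\tilde u-f(\tilde u)\|_{L^2_{x,t}}$ be small in terms of $M$. Then $u$ exists on $[t_1,t_2]$ and is within $C_M\theta$ of $\tilde u$ in $L^\infty_t\dot H^1\cap L^{2p}_{x,t}$.
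\item (Compactness.) A sequence of solutions which is bounded in $L^\infty_t\dot H^1\cap L^{2p}_{x,t}$ on compact intervals has a subsequence converging to a solution, weakly in $\dot H^1$ at each time.
\end{itemize}
After the initial time, solutions are classical and continuous in $L^\infty\cap\dot H^2$; see \cite{BC} and \cite[Proposition 2.1]{CMR}. Nonzero nonnegative data give smooth positive solutions.

The operator $\Delta+pU^{p-1}$ has exactly one positive eigenvalue $e_0$. It is simple, and its eigenfunction $Y>0$ is radial and decays exponentially. We normalize $\|Y\|_2=1$. The kernel in $\dot H^1$ is spanned by $Z^0,\dots,Z^n$. The form $\int|\nabla v|^2-pU^{p-1}v^2$ is nonnegative on $\{v\in\dot H^1:\la v,Y\ra=0\}$, and it vanishes there only on the kernel. See \cite[Section 2.2]{CMR}.

\subsection{The decomposition}
Given $k$ bubbles $U_i$, recall \eqref{def:eps} and define
\begin{gather*}
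\bar U=\sum_iU_i,\qquad r_i=\mu_i^{-2}\sum_{j\ne i}\ve_{ij}^D,\qquad \cR=\sum_i\sum_{j\ne i}\mu_i^{-2}\ve_{ij}^{D+\frac12},\\
\Psi_i=U_i(\bar U^{p-1}-U_i^{p-1}),\qquad\Psi=\sum_i\Psi_i=\Delta\bar U+\bar U^p,\qquad E_i=\Big(\sum_{j\ne i}U_j\Big)^p-\sum_{j\ne i}U_j^p .
\end{gather*}
If $k=1$, then $\Phi=\cR=r_1=0$. The next lemma is proved in Appendix \ref{app:int}.

\begin{lemma}\label{lem:int}
For all parameters, $i\ne j$ and $0\le\gamma\le n$,
\begin{gather}
\int U_iU_j\lesssim\mu_i\mu_j\ve_{ij}^{D-1}\le\min(\mu_i,\mu_j)^2\,\Phi,\qquad\int U_i^pU_j\lesssim\ve_{ij}^D,\label{I1}\\
\|\Psi\|_{\frac{2n}{n+2}}\lesssim\Phi,\qquad\|\Psi\|_2+\mu_i^{-2}\|\Psi_i\|_{\frac{2n}{n+4}}\lesssim\cR^{1/2},\label{I2}\\
\mu_i^{-2}\int E_iU_i\lesssim\Phi r_i,\label{I3}\\
\mu_i^{-2}\la\Psi-E_i,Z_i^\gamma\ra=-\delta_{\gamma0}\,c_*\|Z^0\|_2^2\,r_i+O(\cR).\label{I4}
\end{gather}
\end{lemma}

Let $K^0=U^{p-1}Z^0-\la U^{p-1}Z^0,Y\ra Y$, and $K^\gamma=Z^\gamma$ for $\gamma\ge1$. Then $\la K^\gamma,Y\ra=0$, the matrix $\la K^\gamma,Z^{\gamma'}\ra$ is diagonal and positive, and $|K^\gamma|+\la y\ra|\nabla K^\gamma|\lesssim\la y\ra^{1-n}$. We decompose
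\begin{equation}\label{orth}
u=\bar U+g,\qquad\la g,K_i^\gamma\ra=0\quad\text{for all }i,\gamma,
\end{equation}
and call $a_i=\mu_i^{-2}\la g,Y_i\ra$ the unstable modes.

By \eqref{sob} and \eqref{I1}, the derivatives of $\mu_i^{-2}\la u-\bar U,K_i^\gamma\ra$ along $\mu_j\partial_{\mu_j}$ and $\mu_j\partial_{\xi_j}$ form the matrix $\delta_{ij}\la K^\gamma,Z^{\gamma'}\ra+O(\|u-\bar U\|+\Phi)$. So the implicit function theorem applies with uniform constants. If $\|u-\bar U\|+\Phi$ is small, we can achieve \eqref{orth}, in a locally unique way, by changing $\log\mu_i$ by $O(\|u-\bar U\|)$ and $\xi_i$ by $O(\mu_i\|u-\bar U\|)$. Along a solution the resulting parameters are $C^1$ in time, because $u_t\in C(I;\dot H^{-1})$.

Fix a small $\eta_0=\eta_0(n,k)$. A solution is \emph{in the tube} on $I$ if \eqref{orth} holds on $I$ with $C^1$ parameters and $\|g\|+\Phi\le\eta_0$.

\subsection{Coercivity}
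Estimates of the following type are well known \cite{B,KM1}. We include a proof because the bubbles are in arbitrary relative position.

\begin{lemma}
If \eqref{orth} holds and $\|g\|+\Phi\le\eta_0$, then
\begin{gather}
\|\Delta g\|_2\lesssim\|\Delta g+p\bar U^{p-1}g\|_2\quad\text{provided }\Delta g\in L^2,\label{H2}\\
\int|\nabla g|^2-p\bar U^{p-1}g^2\ge c\|g\|^2-C|a|^2,\label{H1}\\
J(u)\ge kJ(U)+c\|g\|^2-C(|a|^2+\Phi).\label{energy}
\end{gather}
\end{lemma}

\begin{proof}
We use $\bar U^{p-1}\le\sum U_i^{p-1}$. If \eqref{H2} fails for every $\eta_0$, there is a sequence with $\Phi\to0$, $\|\Delta g\|_2=1$ and $\|\Delta g+p\bar U^{p-1}g\|_2\to0$. Let $G_i$ be a weak limit in $\dot H^2$ of $\mu_i^{(n-4)/2}g(\xi_i+\mu_iy)$. In these variables the potentials $U_j^{p-1}$, $j\neq i$, tend to zero in $L^q_{loc}$ for $q<n/2$. Hence $\Delta G_i+pU^{p-1}G_i=0$, and $\la G_i,K^\gamma\ra=0$ by \eqref{sob}. Since $U^{p-1}\in L^{n/3}$ and $G_i\in L^{2n/(n-4)}$, we have $\Delta G_i\in L^{2n/(n+2)}$. So $G_i\in\dot H^1$, and therefore $G_i=0$. Multiplication by $U^{p-1}$ is compact from $\dot H^2$ to $L^2$. Thus $\|\bar U^{p-1}g\|_2\to0$, a contradiction.

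If \eqref{H1} fails, there is a sequence with $\Phi\to0$, $\|g\|=1$, $a\to0$ and $\liminf p\int\bar U^{p-1}g^2\ge1$. The weak limits $G_i$ in $\dot H^1$ of $\mu_i^Dg(\xi_i+\mu_iy)$ are orthogonal to $Y$ and all $K^\gamma$. The $k$ rescalings are asymptotically orthogonal, so
\[
1\le\sum_ip\int U^{p-1}G_i^2\le\sum_i\|G_i\|^2\le1.
\]
Equality forces each $G_i$ to lie in the kernel, hence to vanish. This is a contradiction.

Finally,
\[
J(u)=J(\bar U)-\la\Psi,g\ra+\frac12\int\big(|\nabla g|^2-p\bar U^{p-1}g^2\big)+O(\|g\|^{p+1}),
\]
and $J(\bar U)=kJ(U)+O(\Phi)$ by \eqref{I1}. Now \eqref{I2} and \eqref{H1} give \eqref{energy}.
\end{proof}

\section{Orthogonal equations}\label{sec:orth}

Let $u$ be in the tube. Put
\[
\omega_i=(\omega_i^0,\dots,\omega_i^n)=\mu_i^{-1}(\dot\mu_i,\dot\xi_i),\qquad\cE=\|u_t\|_2^2+\cR .
\]
Then
\begin{equation}\label{geq}
g_t=u_t+\sum_{j,\gamma}\omega_j^\gamma Z_j^\gamma,\qquad u_t=\Delta g+p\bar U^{p-1}g+\Psi+\mathcal N,
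\end{equation}
where $\mathcal N=f(\bar U+g)-\bar U^p-p\bar U^{p-1}g$. Since $1<p<2$, we have $|\mathcal N|\lesssim\min(|g|^p,\bar U^{p-2}g^2)$.

\begin{lemma}
In the tube,
\begin{gather}
\mu_i|\omega_i|+\|g_t\|_2+\|\Delta g\|_2\lesssim\cE^{1/2},\qquad\mu_i^2|\omega_i|\lesssim\|g\|+\Phi,\label{rough}\\
\mu_i^2\dot a_i=e_0a_i+O(\|g\|^p+\Phi).\label{aeq}
\end{gather}
\end{lemma}

\begin{proof}
Differentiating \eqref{orth} and using \eqref{sob} and \eqref{I1}, we get
\[
\mu_i^2|\omega_i|\lesssim\sum_\gamma|\la u_t,K_i^\gamma\ra|+\|g\|\mu_i^2|\omega_i|+\Phi\sum_{j\ne i}\min(\mu_i,\mu_j)^2|\omega_j| .
\]
The first term on the right is $O(\mu_i\|u_t\|_2)$. Dividing by $\mu_i$ and summing over $i$ gives $\sum\mu_i|\omega_i|\lesssim\|u_t\|_2$, hence $\|g_t\|_2\lesssim\|u_t\|_2$. The same term is also $O(\|u_t\|_{\dot H^{-1}})=O(\|g\|+\Phi)$, and summing over $i$ gives the second estimate in \eqref{rough}. By \eqref{H2}, \eqref{geq}, \eqref{I2} and \eqref{sob},
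\[
\|\Delta g\|_2\lesssim\|u_t\|_2+\cR^{1/2}+\|g\|^{p-1}\|\Delta g\|_2 .
\]
This completes \eqref{rough}.

Next, $\mu_i^2\dot a_i=\la g_t,Y_i\ra+O(\mu_i^2|\omega_i|\|g\|)$. Insert \eqref{geq}. We have $\la\Delta g+pU_i^{p-1}g,Y_i\ra=e_0a_i$, $\la Z_i^\gamma,Y_i\ra=0$ and $(\bar U^{p-1}-U_i^{p-1})Y_i\lesssim\Psi$. The remaining terms are therefore $O(\|g\|^p+\Phi)$, by \eqref{I1}, \eqref{I2} and \eqref{rough}.
\end{proof}

\begin{lemma}\label{lem:refined}
In the tube there are $\nu_i=\mu_i(1+O(\|g\|))$ and $\sigma_i=c_*+O(\|g\|+\Phi)$, depending continuously on $(g,\mu,\xi)$, such that
\begin{equation}\label{refined}
\frac{\dot\nu_i}{\nu_i}=\sigma_ir_i+O(\cE),\qquad\frac{|\dot\xi_i|}{\mu_i}\lesssim\Phi r_i+\cE .
\end{equation}
\end{lemma}

\begin{proof}
Test \eqref{geq} with $\mu_i^{-2}Z_i^\gamma$, and note that $|Z_i^\gamma|\lesssim U_i$. The term $\Delta g+pU_i^{p-1}g$ gives zero. By Rellich's inequality, \eqref{I2} and \eqref{rough},
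\begin{gather*}
\mu_i^{-2}\int|\mathcal N|U_i\lesssim\mu_i^{-2}\int U_i^{p-1}g^2\lesssim\int\frac{g^2}{|x-\xi_i|^4}\lesssim\cE,\\
\mu_i^{-2}\int\Psi_i|g|\lesssim\cR^{1/2}\|\Delta g\|_2\lesssim\cE .
\end{gather*}
For $j\ne i$, since $2(D-1)\ge D+\frac12$,
\[
\mu_i^{-2}|\omega_j|\int U_iU_j\lesssim\mu_j|\omega_j|\cdot\mu_i^{-1}\ve_{ij}^{D-1}\lesssim\cE .
\]
Together with \eqref{I4}, this gives
\begin{equation}\label{test}
\mu_i^{-2}\la g_t,Z_i^\gamma\ra=\|Z^\gamma\|_2^2\big(\omega_i^\gamma-\delta_{\gamma0}c_*r_i\big)+\mu_i^{-2}\la E_i,Z_i^\gamma\ra+O(\cE).
\end{equation}
For $\gamma\ge1$, the left side equals $-\mu_i^{-2}\la g,\partial_tZ_i^\gamma\ra$ by \eqref{orth}. This is $O(\mu_i|\omega_i|\|\Delta g\|_2)=O(\cE)$ by \eqref{sob}. With \eqref{I3}, we obtain the bound on $\dot\xi_i$.

For $\gamma=0$, put $b_i=\mu_i^{-2}\la g,Z_i^0\ra=O(\|g\|)$. Since $y\cdot\nabla Z^0=-2DZ^0+O(\la y\ra^{-n})$,
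\[
\partial_t(\mu_i^{-2}Z_i^0)=(D-2)\omega_i^0\mu_i^{-2}Z_i^0+O\big(|\omega_i|\mu_i^{-2}(\la y\ra^{1-n})_{\mu_i,\xi_i}\big).
\]
Let $P_i=\|Z^0\|_2^2+(D-2)b_i$. By \eqref{test} and \eqref{sob},
\[
\dot b_i=P_i\omega_i^0-c_*\|Z^0\|_2^2r_i+\mu_i^{-2}\la E_i,Z_i^0\ra+O(\cE).
\]
So the first equation in \eqref{refined} holds with
\[
\nu_i=\mu_i\big(P_i/\|Z^0\|_2^2\big)^{-\frac1{D-2}},\qquad\sigma_ir_i=P_i^{-1}\big(c_*\|Z^0\|_2^2r_i-\mu_i^{-2}\la E_i,Z_i^0\ra\big),
\]
and $\sigma_1=c_*$ if $k=1$. The estimate on $\sigma_i$ follows from \eqref{I3}.
\end{proof}

\section{A monotonicity formula}\label{sec:mono}

\begin{prop}\label{prop:mono}
If $u$ is in the tube on $[t_1,t_2]$, then
\begin{gather}
\Phi(t_1)+\int_{t_1}^{t_2}\cR\lesssim\Phi(t_2),\label{M1}\\
\big|\|g(t_2)\|^2-\|g(t_1)\|^2\big|+\int_{t_1}^{t_2}\cE\lesssim J(u(t_1))-J(u(t_2))+\Phi(t_2)\lesssim1,\label{M2}\\
\mu_i(t_1)\lesssim\mu_i(t_2),\qquad|\xi_i(t_2)-\xi_i(t_1)|\lesssim\mu_i(t_2)\Big(\Phi(t_2)+\int_{t_1}^{t_2}\cE\Big).\label{M3}
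\end{gather}
\end{prop}

\begin{proof}
Define $\tilde d_{ij},\tilde\ve_{ij},\tilde\Phi$ by \eqref{def:eps} with $\nu$ in place of $\mu$. They are comparable to $d_{ij},\ve_{ij},\Phi$. By \eqref{refined},
\begin{align*}
\frac d{dt}\log\tilde\ve_{ij}&=\sum_{\iota\in\{i,j\}}\bigg[\Big(1-\frac{2\nu_\iota^2}{\tilde d_{ij}^2}\Big)\frac{\dot\nu_\iota}{\nu_\iota}+O\Big(\frac{|\dot\xi_\iota|}{\mu_\iota}\Big)\bigg]
\ge\sum_{\iota\in\{i,j\}}\Big(\frac{c_*}2-C\frac{\mu_\iota^2}{d_{ij}^2}\Big)r_\iota-C\cE .
\end{align*}
Multiply by $\frac12\tilde\ve_{ij}^{1/2}$ and sum. Since $\sum_{i\ne j}\ve_{ij}^{1/2}r_i\ge\cR$, we obtain
\[
\frac d{dt}\tilde\Phi\ge c\cR-C\sum_i\sum_{j,j'\ne i}d_{ij}^{-2}\ve_{ij}^{1/2}\ve_{ij'}^D-C\Phi\cE .
\]
We have both $d_{ij}^{-2}\le\mu_i^{-2}$ and $d_{ij}^{-2}=\ve_{ij}/(\mu_i\mu_j)$. By Young's inequality, for any $\kappa>0$,
\[
d_{ij}^{-2}\ve_{ij}^{1/2}\ve_{ij'}^D\le\kappa\,\frac{\ve_{ij'}^{D+1/2}}{\mu_i^2}+C_\kappa\ve_{ij}\,\frac{\ve_{ij}^{D+1/2}}{\mu_i\mu_j}\le(\kappa+C_\kappa\Phi^2)\cR .
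\]
Choose $\kappa$ and then $\eta_0$ small. Then $\frac d{dt}\tilde\Phi\ge c\cR-C\tilde\Phi\|u_t\|_2^2$, that is,
\[
\frac d{dt}\big(e^{-CJ(u)}\tilde\Phi\big)\ge ce^{-CJ(u)}\cR .
\]
Since $|J(u)|\lesssim1$ in the tube, \eqref{M1} follows. The energy identity and $|\frac d{dt}\|g\|^2|\le2\|\Delta g\|_2\|g_t\|_2\lesssim\cE$ then give \eqref{M2}.

By \eqref{refined} and \eqref{M2}, $\mu_i(t)$ is comparable to the nondecreasing function $\mu_i(t_1)\exp\int_{t_1}^t\sigma_ir_i$. Hence $\sup_{[t_1,t_2]}\mu_i+\int_{t_1}^{t_2}\mu_ir_i\lesssim\mu_i(t_2)$. Integrating the bound on $\dot\xi_i$ gives \eqref{M3}.
\end{proof}

By \eqref{sob}, \eqref{rough} and \eqref{M2}, a solution in the tube on $I$ satisfies
\begin{equation}\label{S}
\|g\|_{L^{2p}(\Rn\times I)}\lesssim1,\qquad\|u\|^{2p}_{L^{2p}(\Rn\times I)}\lesssim1+\sum_i\int_I\mu_i^{-2}.
\end{equation}
In view of \eqref{M3}, it cannot blow up while in the tube.

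\begin{corollary}\label{cor:trap}
There is $\eta_1=\eta_1(n,k)>0$ with the following property. Let $u$ be a solution on $[t_1,t_2]$ with $J(u(t_1))-J(u(t_2))\le\eta_1$. If \eqref{orth} holds at $t_2$ with $\|g\|+\Phi\le\eta_1$, then $u$ is in the tube on $[t_1,t_2]$. For $k=1$, the hypothesis may be made at $t_1$ instead.
\end{corollary}

\begin{proof}
Continue the decomposition backward from $t_2$. As long as $u$ is in the tube, \eqref{M1} and \eqref{M2} give $\|g\|^2+\Phi\lesssim\eta_1$, so it cannot leave. For $k=1$ we have $\Phi=0$, and the argument also works forward.
\end{proof}

\begin{lemma}\label{lem:decay}
Let $u$ be in the tube on $I=[T,0]$ or $I=(-\infty,0]$. Suppose that $\mu_i\le M$ for all $i$, and $\sup_IJ(u)\le kJ(U)+M\inf_I\Phi$. Then, for $t\in I$ with $t\le-1$,
\[
\|g(t)\|^2+\Phi(t)+\int_{\inf I}^t\cE\le C_M|t|^{-\frac1{n-1}} .
\]
\end{lemma}

\begin{proof}
We have $|a_i|\lesssim\mu_i\|\Delta g\|_2$ and $\Phi^{n-1}\lesssim M^2\cR$. Since $\int_I\cE\lesssim1$, there is $t_2\in[t,0]$ with $|a(t_2)|^2+\Phi(t_2)^{n-1}\le C_M|t|^{-1}$. For $t_1\le t$ in $I$, the hypothesis and \eqref{energy} give
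\[
J(u(t_1))-J(u(t_2))+c\|g(t_2)\|^2\le C_M\big(|a(t_2)|^2+\Phi(t_2)\big).
\]
Now apply \eqref{M1} and \eqref{M2}.
\end{proof}

\section{The classification}\label{sec:class}

\subsection{Quantization of the energy}
We use Struwe's theorem \cite{St} (see also \cite{BaC}) in the following form. If $u_N\ge0$, $J(u_N)$ is bounded and $J'(u_N)\to0$ in $\dot H^{-1}$, then along a subsequence $\|u_N-\bar U_N\|\to0$. Here $\bar U_N$ is a sum of a fixed number $k\ge0$ of bubbles, with $\Phi\to0$.

\begin{lemma}\label{lem:PS}
Let $u\ge0$ be a solution on $(-\infty,0]$ or $[0,\infty)$ with $J(u)$ bounded. Then $J'(u(t_N))\to0$ in $\dot H^{-1}$ for some sequence with $|t_N|\to\infty$. In particular, $J(u(t))\to kJ(U)$ as $|t|\to\infty$, for an integer $k\ge0$.
\end{lemma}

\begin{proof}
Since $u_t\in L^2_{x,t}$, the function $v=u-u(0)$ satisfies $\|v(t)\|_2=o(|t|^{1/2})$. We can also choose $t_N$ with $|t_N|^{1/2}\|u_t(t_N)\|_2\to0$. At time $t_N$, with $s=|t_N|$, we have
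\begin{align*}
\|(1-e^{s\Delta})u_t\|_{\dot H^{-1}}&\lesssim s^{1/2}\|u_t\|_2,\\
\|e^{s\Delta}\Delta u\|_{\dot H^{-1}}&\lesssim\|e^{s\Delta}u(0)\|+s^{-1/2}\|v\|_2,\\
\|e^{s\Delta}u^p\|_{\frac{2n}{n+2}}&\lesssim\|e^{s\Delta}u(0)^p\|_{\frac{2n}{n+2}}+\big(s^{-1/2}\|v\|_2\big)^p .
\end{align*}
The last line uses $u^p\lesssim u(0)^p+|v|^p$ and the heat estimate from $L^{2/p}$. All the right sides tend to zero, and $J'(u)=-u_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forward}]
$\bullet$ \emph{The energy is bounded.} We use Levine's concavity argument \cite{L}. Let $v=u-u(0)$, $M(t)=\frac12\int_0^t\|v\|_2^2$ and $2<\theta'<\theta<p+1$. By Young's inequality,
\[
M''=-\la J'(u),u-u(0)\ra\ge-\theta J(u)-C.
\]
If $J(u)\to-\infty$, then $M\to\infty$ and $M''\ge\theta'\int_0^t\|u_t\|_2^2$ for large $t$. Hence $MM''\ge\frac{\theta'}2(M')^2$. So $M^{1-\theta'/2}$ is positive, eventually concave, and tends to zero, which is impossible.

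$\bullet$ \emph{The number of bubbles.} Take $t_N$ and $k$ from Lemma \ref{lem:PS}. If $k=0$, the small data theory gives $\|u(t)\|\to0$. Suppose $k\ge2$, and fix $t_*$ with $J(u(t_*))\le kJ(U)+\eta_1$. Corollary \ref{cor:trap} and \eqref{M1} on $[t_*,t_N]$ give a sequence of decompositions of the fixed function $u(t_*)$, with $\|g\|\le\eta_0$ and $\Phi\to0$. Along a subsequence, one of the bubbles $U_i$ tends weakly to zero. But $\int\nabla u(t_*)\cdot\nabla U_i\ge\|U\|^2-\eta_0\|U\|$, a contradiction.

If $k=1$, then $u$ stays in the tube after some $t_N$ by Corollary \ref{cor:trap}. By \eqref{M2}, $\|g\|\to0$ and $\cE$ is integrable. By \eqref{refined}, $\log\mu_1$ and $\xi_1$ converge.
\end{proof}

We record a consequence for the potential well sets of \cite{PS},
\[
\cK^\pm=\{v\in\dot H^1:\ J(v)<J(U),\ \pm(\|v\|-\|U\|)>0\}.
\]
By the sharp Sobolev inequality, $J(v)\ge\|v\|^2/n$ when $\|v\|\le\|U\|$, and $J(U)=\|U\|^2/n$. Hence $\cK^\pm$ are disjoint open sets with union $\{J<J(U)\}$, and each is forward invariant.

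\begin{corollary}\label{cor:K}
A nonnegative solution which enters $\cK^+$ blows up in finite time. One which enters $\cK^-$ is global, tends to $0$ in $\dot H^1$, and has finite forward $L^{2p}_{x,t}$ norm.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:forward} and the small data theory, we need only exclude blow-up in $\cK^-$. There $\sup_t\|u\|<\|U\|$ and $u_t\in L^2_{x,t}$. If $u$ blows up in finite time, it is unbounded, since $2p>p+1$. Rescale at a sequence of points where $u$ tends to infinity and is at least half of its running supremum. By parabolic estimates, the limit is a nonzero solution $w$ with $\|w\|<\|U\|$. It is stationary because $u_t\in L^2_{x,t}$. This contradicts the sharp Sobolev inequality.
\end{proof}

\subsection{The equations for towers}\label{sec:towers}
Fix a configuration. We index the bubbles by the pairs $i=(l,j)$, and put $q_i=q_l$. In case (A) we add the index $0$, with $q_0=0$. The parameters are called \emph{adapted} if
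\[
|\xi_i-q_i|\le\mu_i,\qquad\mu_{l,k_l}\le\dots\le\mu_{l,1}\le c(\cC),\qquad\tfrac12\le\mu_0\le2,
\]
where $c(\cC)$ is small and the last condition is absent in case (B). Let $\hat r_0=0$. Let $\hat r_{l,j}$ be the sum defining $r_{l,j}$, with the indices $(l,j')$, $j'>j$, omitted. An omitted index $i'$ satisfies $d_{ii'}\approx\mu_i$, so $\mu_i^{-2}\ve_{ii'}^D\approx\mu_{i'}^{-2}\ve_{ii'}^{D+2}$. Hence $0\le r_i-\hat r_i\lesssim\cR$ for all $i$. Directly from the definitions,
\begin{equation}\label{rhat}
\hat r_{l,j}\approx\mu_{l,j}^{D-2}\mu_{l,j-1}^{-D}\quad(j\ge2),\qquad
\hat r_{l,1}\approx\begin{cases}\mu_{l,1}^{D-2}&\text{in case (A)},\\ \mu_{l,1}^{D-2}\sum_{l'\ne l}\mu_{l',1}^D&\text{in case (B)}.\end{cases}
\end{equation}

Let $u$ be in the tube, with adapted parameters, on an interval with left endpoint $T$. If $T=-\infty$, assume $\|g\|\to0$ there. By \eqref{refined} and \eqref{M2}, we can define nondecreasing functions $\lambda_i$ by
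\begin{equation}\label{lambda}
\dot\lambda_i=\sigma_i\hat r_i\lambda_i,\qquad\lim_{t\to T}\lambda_i/\mu_i=1,
\end{equation}
and they satisfy
\begin{equation}\label{lambdamu}
\Big|\log\frac{\lambda_i(t)}{\mu_i(t)}\Big|\lesssim\sup_{t'\le t}\|g(t')\|+\int_T^t\cE\lesssim1 .
\end{equation}
In case (B), \eqref{rhat} gives, for a constant $C_1\ge1$,
\begin{equation}\label{base}
\frac d{dt}\lambda_{l,1}^2\approx\lambda_{l,1}^D\sum_{l'\ne l}\lambda_{l',1}^D,\qquad\text{and hence}\qquad\frac d{dt}\lambda_{l,1}^2\le C_1\frac d{dt}\sum_{l'\ne l}\lambda_{l',1}^2 .
\end{equation}

\begin{prop}\label{prop:asym}
Let $u$ be in the tube on $(-\infty,0]$ with $J(u)\le kJ(U)$. Then all $\mu_i$ and $\xi_i$ converge as $t\to-\infty$, and at most one $\mu_i$ has a positive limit. Let $\cC$ be the configuration of the limits of $\xi_i$, counted with multiplicity, over the indices with $\mu_i\to0$.

If one scale has a positive limit, and we normalize so that its bubble tends to $U$, then {\rm(A)} holds. Otherwise {\rm(B)} holds.
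\end{prop}

\begin{proof}
In this proof constants may depend on $u$. The scales are bounded by \eqref{M3}, so Lemma \ref{lem:decay} applies. By \eqref{refined}, $\log\nu_i$ is the sum of a nondecreasing function and a function with a finite limit at $-\infty$. So $\mu_i$ converges. By \eqref{M3}, $\xi_i$ converges to a point $q_i$, and
\begin{equation}\label{center}
|\xi_i-q_i|\lesssim|t|^{-\epsilon}\mu_i .
\end{equation}
Since $\Phi\to0$, at most one scale has a positive limit. If $q_i=q_{i'}$ with $i\ne i'$, then \eqref{center} and $\Phi\lesssim|t|^{-\epsilon}$ show that the smaller of $\mu_i/\mu_{i'}$ and $\mu_{i'}/\mu_i$ is $O(|t|^{-\epsilon})$. By continuity, the order of these two scales is eventually fixed. So we can label the bubbles so that the parameters are adapted for very negative $t$. By \eqref{lambdamu}, $\lambda_i=(1+O(|t|^{-\epsilon}))\mu_i$.

$\bullet$ \emph{One scale has a positive limit.} Here $\lambda_0\equiv1$ and $\mu_{l,j}\lesssim\Phi^2\lesssim|t|^{-\epsilon}$. So $\hat r_{l,j}$ is given, up to a factor $1+O(|t|^{-\epsilon})$, by the term with index $(l,j-1)$ if $j\ge2$, and by the term with index $0$ if $j=1$. Writing $\lambda_{l,0}=1+|q_l|^2$, we obtain
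\[
-\frac d{dt}\lambda_{l,j}^{2-D}=(D-2)c_*\lambda_{l,j-1}^{-D}\big(1+O(|t|^{-\epsilon})\big).
\]
Since $(D-2)\alpha_j=1+D\alpha_{j-1}$, induction on $j$ gives $\lambda_{l,j}=\beta_{l,j}|t|^{-\alpha_j}(1+O(|t|^{-\epsilon}))$. With \eqref{center}, this yields $\|u-W_\cC\|\lesssim|t|^{-\epsilon}$. Lemma \ref{lem:point} gives the pointwise bound. The $L^2$ bound follows from it, because $\|W_\cC\|_2\lesssim1$.

$\bullet$ \emph{All scales tend to zero.} Integrating \eqref{base} from $-\infty$ gives
\begin{equation}\label{balance}
\lambda_{l,1}^2\le C_1\sum_{l'\ne l}\lambda_{l',1}^2\qquad\text{for every }l .
\end{equation}
Hence $m\ge2$, and the two largest $\lambda_{l,1}$ are comparable. So $\Lambda=\sum_l\lambda_{l,1}^2$ satisfies $\dot\Lambda\approx\Lambda^D$, and $\Lambda\approx|t|^{-1/(D-1)}$. By \eqref{rhat},
\[
-\frac d{dt}\lambda_{l,1}^{2-D}\approx\Lambda^{D/2},\qquad-\frac d{dt}\lambda_{l,j}^{2-D}\approx\lambda_{l,j-1}^{-D}\quad(j\ge2).
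\]
The first relation gives $\lambda_{l,1}\approx|t|^{-1/(n-4)}$. The second gives $\lambda_{l,j}\approx|t|^{-\alpha_j'}$, since $(D-2)\alpha_j'=1+D\alpha'_{j-1}$. With \eqref{center}, this is (B).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Take $t_N\to-\infty$ and $k$ from Lemma \ref{lem:PS}. Then $\sup J(u)=kJ(U)$. If $k=0$, the small data theory gives $u=0$. So $k\ge1$, and by Corollary \ref{cor:trap}, $u$ is in the tube on $(-\infty,t_N]$ for large $N$. Proposition \ref{prop:asym} applies after a time translation, which does not affect (A) or (B).
\end{proof}

\section{The fixed point argument}\label{sec:fixed}

Fix a configuration and one of the cases (A), (B), with $m\ge2$ in case (B). We use the indices of Section \ref{sec:towers}. We choose $\delta>0$ small and then $\eta\in(0,\delta^4]$ small. Let $T\le-1/\eta$. Implicit constants are independent of $\delta$, $\eta$ and $T$.

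\subsection{The problem on a finite interval}
Let $z_{l,j}\in(0,\eta]$ and $a_i\in[-\delta,\delta]$. At time $T$ set
\[
\xi_i=q_i,\qquad\mu_0=1,\qquad\mu_{l,j}=z_{l,1}\cdots z_{l,j},\qquad u(T)=\bar U+g .
\]
Here $g$ is the element of $\operatorname{span}\{Y_i,Z_i^\gamma\}$ which satisfies \eqref{orth} and has unstable modes $a_i$. By \eqref{I1}, the linear system for $g$ is diagonal up to $O(\Phi)$. So $g$ is unique, and its coefficients differ by $O(\Phi)$ from those of $\sum a_iY_i$. In particular $u(T)>0$, and $u(T)$ is radial if all $q_i=0$.

For small $a\ne0$ we have $J(U+aY)<J(U)$, $U/2\le U+aY\le 2U$ and $|\Delta(U+aY)|\lesssim U^p$. Using \eqref{I1} and the superadditivity of $s^{p+1}$, we obtain
\begin{equation}\label{JT}
J(u(T))\le kJ(U)+C\Phi(T).
\end{equation}

Solve \eqref{eq} from time $T$, define $\lambda_i$ by \eqref{lambda}, and put
\[
z_{l,1}(t)=\lambda_{l,1}(t),\qquad z_{l,j}(t)=\lambda_{l,j}(t)/\lambda_{l,j-1}(t)\quad(j\ge2).
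\]
Let $\tau\in[T,0]$ be the first time at which some $z_i=\eta$ or some $|a_i|=\delta$. Put $\tau=0$ if there is no such time.

\begin{lemma}\label{lem:boot}
The solution exists on $[T,\tau]$, is in the tube with adapted parameters, and satisfies
\begin{equation}\label{boot}
\|g\|+\Big|\log\frac{\lambda_i}{\mu_i}\Big|+\frac{|\xi_i-q_i|}{\mu_i}\lesssim\delta,\qquad\Phi\lesssim\eta^{1/2},\qquad0\le\frac d{dt}\lambda_i^2\lesssim\eta^D .
\end{equation}
For $T\le t\le\tau$,
\begin{equation}\label{lower}
z_{l,j}(t)^{2-D}\le z_{l,j}(\tau)^{2-D}+C|t|\prod_{j'<j}z_{l,j'}(t)^{-2}.
\end{equation}
The map $\cF:(z,a)(T)\mapsto(z,a)(\tau)$ is continuous.
\end{lemma}

\begin{proof}
Consider an interval $[T,t]$ on which $u$ is in the tube, the parameters are adapted, $z_i\le\eta$ and $|a_i|\le\delta$. By \eqref{lambdamu}, all $\ve_{ii'}\lesssim\eta$ there. This gives the last two bounds in \eqref{boot}. By \eqref{JT} and \eqref{energy},
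\[
\|g(t)\|^2+J(u(T))-J(u(t))\lesssim\delta^2 .
\]
Now \eqref{M2}, \eqref{M3} and \eqref{lambdamu} give the first bound. These bounds imply the tube and adaptedness conditions with strict inequalities. By \eqref{S} and continuity, they hold up to time $\tau$.

By \eqref{rhat} and \eqref{lambda}, $\dot z_{l,j}\le Cz_{l,j}^{D-1}\prod_{j'<j}z_{l,j'}^{-2}$. The product $\prod_{j'<j}z_{l,j'}$ is nondecreasing, so \eqref{lower} follows.

For continuity, it suffices to show that every exit is transversal. If $|a_i|=\delta$, then $a_i\dot a_i>0$ by \eqref{aeq} and \eqref{boot}. Always $\dot z_{l,1}>0$. If $j\ge2$ and $z_{l,j}=\eta$, then
\[
\hat r_{l,j}\approx\eta^{D-2}\mu_{l,j-1}^{-2},\qquad\hat r_{l,j-1}\lesssim\eta^D\mu_{l,j-1}^{-2},
\]
so $\dot z_{l,j}>0$.
\end{proof}

We use Browder's theorem \cite{Br}: if $\cB\subset\mathbb R^N$ is compact and convex and $F:\cB\times[0,1]\to\cB$ is continuous, then $\{(X,s):F(X,s)=X\}$ contains a connected set which meets both $s=0$ and $s=1$.

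\begin{prop}\label{prop:shoot}
Let $X^*(s)=(z^*(s),a^*(s))$, $0\le s\le1$, be a continuous path with $0<z_i^*\le\eta/2$ and $|a_i^*|\le\delta/2$. There is a connected set $\Gamma_T$ of pairs $(X,s)$, meeting $s=0$ and $s=1$, such that the solution with $(z,a)(T)=X$ has $\tau=0$ and $(z,a)(0)=X^*(s)$.
\end{prop}

\begin{proof}
Let $\cB=\prod[\underline z_{l,j},\eta]\times[-\delta,\delta]^k$. By \eqref{lower} with $t=T$, we can choose $\underline z_{l,j}>0$, inductively in $j$, so small that $z_{l,j}(\tau)<\min_sz^*_{l,j}(s)$ on the face $z_{l,j}=\underline z_{l,j}$. On all other faces, $\tau=T$ and $\cF$ is the identity. Thus each component of $\cF(X)-X^*(s)$ is positive on the corresponding upper face and negative on the lower one.

Apply Browder's theorem to $F(X,s)=\Pi(X-\cF(X)+X^*(s))$, where $\Pi$ is the nearest point projection onto $\cB$. By the signs on the faces, fixed points are interior and satisfy $\cF(X)=X^*(s)$. This forces $\tau=0$.
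\end{proof}

\begin{lemma}\label{lem:limit}
Fix $\delta,\eta$ and the path. Let $u_T$ be solutions given by Proposition \ref{prop:shoot}, with $T\to-\infty$. A subsequence converges to a positive ancient solution $u$, and the functions $\mu_i,\xi_i,\lambda_i,a_i$ converge too. The limit is in the tube on $(-\infty,0]$, and satisfies \eqref{boot} and $J(u)\le kJ(U)$.

In case {\rm(A)}, $u$ satisfies {\rm(A)} with the given configuration. In case {\rm(B)}, $u$ satisfies {\rm(B)} with the given configuration, provided each $u_T$ satisfies \eqref{balance} on $[T,0]$.
\end{lemma}

\begin{proof}
By \eqref{lower} with $\tau=0$ and induction on $j$, the scales are bounded below on compact intervals, uniformly in $T$. So the parameters are locally equi-Lipschitz by \eqref{rough} and \eqref{boot}, and $u_T$ is locally bounded in $L^{2p}_{x,t}$ by \eqref{S}. We can therefore pass to the limit, preserving \eqref{orth} and \eqref{boot}.

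By \eqref{JT} and \eqref{M1}, Lemma \ref{lem:decay} applies to $u_T$ uniformly in $T$. With \eqref{M3} and \eqref{lambdamu}, it gives
\[
\|g\|+\Phi+|\log(\lambda_i/\mu_i)|+|\xi_i-q_i|\lesssim|t|^{-\epsilon}\qquad(T\le t\le-1).
\]
This passes to the limit. Hence $J(u(t))\to kJ(U)$ and $\xi_i\to q_i$ as $t\to-\infty$, and Proposition \ref{prop:asym} applies. In case (A), $\lambda_0\equiv1$, so $U_0\to U$. In case (B), at most one scale has a positive limit, so \eqref{balance} shows that none has.
\end{proof}

\subsection{Dissipation of the concentrated bubbles}

\begin{lemma}\label{lem:exit}
Fix $\delta$ small, and let $\eta$ be sufficiently small. Let $u$ be a solution from Proposition \ref{prop:shoot} or Lemma \ref{lem:limit}, with $a_i(0)=-\delta/2$ for all $i\ne0$. Then $u$ exists up to $t=1$, and $\|u\|_{L^{2p}(\Rn\times[0,1])}\le1/\eta$. Moreover:
\begin{itemize}
\item in case {\rm(B)}, $u(1)\in\cK^-$;
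\item in case {\rm(A)}, $\|u(1)-U\|\lesssim\delta$, and $u(1)\in\cK^\pm$ if $a_0(0)=\pm\delta/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Take any sequence $u_N$ of such solutions, with $\eta_N\to0$ and starting times $T_N\in[-\infty,-1/\eta_N]$. It suffices to prove the conclusions along a subsequence. By \eqref{JT} or Lemma \ref{lem:limit}, $\sup J(u_N)\le kJ(U)+o(1)$.

$\bullet$ \emph{The profiles.} Let $S_i^N$ be the rescaling
\[
(S_i^Nv)(x,t)=\mu_i(0)^{-D}\,v\big((x-\xi_i(0))/\mu_i(0),\,t/\mu_i(0)^2\big).
\]
Consider $(S_i^N)^{-1}u_N$ on a compact interval in $(-\infty,0]$. By \eqref{boot}, for large $N$ its $i$-th bubble has scale $1+O(\delta)$ and center $O(\delta)$. The other bubbles tend weakly to zero. The remainder is bounded in $L^{2p}_{x,t}$ by \eqref{S}, and the time derivative of the solution is bounded in $L^2_{x,t}$.

Hence a subsequence converges, weakly at each time, to an ancient solution $v_i\ge0$ with $\|v_i(t)-U\|\lesssim\delta$ for $t\le0$. By Lemma \ref{lem:PS}, its energy tends to $J(U)$ at $-\infty$. So
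\begin{equation}\label{Jv}
J(v_i(0))=J(U)-\int_{-\infty}^0\|\partial_tv_i\|_2^2 .
\end{equation}
Also $v_i(0)=U+\bar a_iY+G_i$, where $\bar a_i=\lim a_i(0)$, $\|G_i\|\lesssim\delta$, and $G_i$ is orthogonal to $Y$ and all $K^\gamma$.

$\bullet$ \emph{If $\bar a_i=\pm\delta/2$, then $v_i(0)\in\cK^\pm$.} If $v_i$ were stationary, testing its equation with $Y$ would give $e_0\bar a_i=O(\delta^p)$, which is false. So $J(v_i(0))<J(U)$ by \eqref{Jv}. By \eqref{H1} with $k=1$, the function $\theta\mapsto J(U+\bar a_iY+\theta G_i)$ is convex on $[0,1]$. It is below $J(U)$ at both ends, hence everywhere. Finally $U+\bar a_iY\in\cK^\pm$, because $\|U+aY\|^2=\|U\|^2+2a\int U^pY+O(a^2)$. The claim follows by connectedness.

$\bullet$ \emph{The remainder vanishes.} Write $u_N(0)=\sum_i(S_i^Nv_i)(0)+R_N$. Then $\|R_N\|\lesssim\delta$, and $R_N$ tends weakly to zero in each of the $k$ rescalings. By the Brezis--Lieb lemma,
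\[
J(u_N(0))=\sum_iJ(v_i(0))+J(R_N)+o(1).
\]
On time derivatives, the $S_i^N$ act as asymptotically orthogonal isometries of $L^2(\Rn\times(-\infty,0))$. Bessel's inequality and \eqref{Jv} give
\[
J(u_N(0))\le kJ(U)-\int_{T_N}^0\|\partial_tu_N\|_2^2+o(1)\le\sum_iJ(v_i(0))+o(1).
\]
So $J(R_N)\le o(1)$. Since $R_N$ is small, $\|R_N\|\to0$.

$\bullet$ \emph{Superposition.} By Corollary \ref{cor:K}, each $v_i$ with $i\ne0$ is global, tends to zero, and belongs to $L^{2p}(\Rn\times(0,\infty))$. By stability near $U$, $v_0$ exists on $[0,4]$ and stays $O(\delta)$-close to $U$. Put $\tilde u_N=\sum_iS_i^Nv_i$ on $[0,1]$. Approximating the $v_i$ in $L^{2p}_{x,t}$ by bounded functions with compact support, and using $\Phi(0)\to0$, we find
\[
\Big\|f(\tilde u_N)-\sum_if(S_i^Nv_i)\Big\|_{L^2(\Rn\times[0,1])}\to0 .
\]
By stability, $u_N$ exists on $[0,1]$, is bounded there in $L^{2p}_{x,t}$, and $\|u_N(1)-\tilde u_N(1)\|\to0$. For $i\ne0$ we have $\mu_i(0)\to0$, so $\|(S_i^Nv_i)(1)\|\to0$. Thus $u_N(1)\to0$ in case (B).

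In case (A), we may assume $(\mu_0(0),\xi_0(0))\to(\mu,\xi)=(1,0)+O(\delta)$. Then $u_N(1)\to(v_0(\mu^{-2}))_{\mu,\xi}$ in $\dot H^1$. Since $\cK^\pm$ are open, scale and translation invariant, and forward invariant, the conclusions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2) and (3)]
Fix $\delta$ and $\eta$ as in Lemma \ref{lem:exit}. Throughout, $a_i^*=-\delta/2$ for $i\ne0$.

$\bullet$ \emph{The solutions $u^\pm$.} In case (A), take $z_i^*=\eta/2$ and $a_0^*(s)=(s-\frac12)\delta$. Choose points of $\Gamma_T$ with $s=0$, or with $s=1$, and let $T\to-\infty$. By Lemmas \ref{lem:limit} and \ref{lem:exit}, the limits satisfy (A) and enter $\cK^-$ and $\cK^+$ respectively. Corollary \ref{cor:K} gives their forward behavior.

$\bullet$ \emph{The solution $u^0$.} Keep the same path. The points of $\Gamma_T$ whose solutions enter $\cK^-$, and those whose solutions enter $\cK^+$, form two disjoint relatively open sets. Both are nonempty by Lemma \ref{lem:exit}. Since $\Gamma_T$ is connected, it contains a point whose solution $u_T$ has $J(u_T)\ge J(U)$ throughout its life span.

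We have $\|u_T(1)-U\|\lesssim\delta$, so the energy lost after $t=1$ is $O(\delta^2)$. Apply Corollary \ref{cor:trap}, \eqref{M2}, \eqref{refined} and \eqref{S} with $k=1$. They show that $u_T$ is global and that $\|u_T(t)-U\|\lesssim\delta$ for $t\ge1$. With Lemma \ref{lem:exit}, they also bound its $L^{2p}_{x,t}$ norm on compact intervals of $[0,\infty)$, uniformly in $T$.

A subsequence therefore converges to an eternal solution $u^0$. It satisfies (A) by Lemma \ref{lem:limit}, and it stays $O(\delta)$-close to $U$ for $t\ge1$. By Theorem \ref{thm:forward}, it converges to a bubble. If $m=1$ and $q_1=0$, all initial data above are radial, and so are $u^-,u^0,u^+$.

$\bullet$ \emph{Case} (B). Choose $\kappa>0$ with $(1+C_1m)\kappa^2<\frac14$. Let $(z^*_{1,1},z^*_{2,1})$ run along the segment from $(\eta/2,\kappa\eta)$ to $(\kappa\eta,\eta/2)$, and let all other $z_i^*$ equal $\kappa\eta$. At a point of $\Gamma_T$ with $s=0$, \eqref{base} gives
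\[
\lambda_{1,1}(T)^2\ge\frac{\eta^2}4-C_1m\kappa^2\eta^2>\kappa^2\eta^2\ge\max_{l\ne1}\lambda_{l,1}(T)^2 .
\]
In the same way, $\lambda_{2,1}(T)$ is strictly the largest when $s=1$. By connectedness, at some point of $\Gamma_T$ we have $\lambda_{1,1}(T)=\max_{l\ne1}\lambda_{l,1}(T)$. For this solution \eqref{balance} holds at time $T$, and by \eqref{base} it holds on $[T,0]$. Lemma \ref{lem:limit} gives an ancient solution satisfying (B). By Lemma \ref{lem:exit} and Corollary \ref{cor:K}, it is eternal and tends to zero.
\end{proof}

\appendix

\section{Estimates for the interaction of bubbles}\label{app:int}

\begin{proof}[Proof of Lemma \ref{lem:int}]
Put $\rho_i=\mu_i+|x-\xi_i|$, so that $U_i\approx\mu_i^D\rho_i^{2-n}$. For a fixed pair $i\ne j$, write $d=d_{ij}$ and $\ve=\ve_{ij}$. Since $\rho_i+\rho_j\ge d$, we have $\rho_j\gtrsim d+\rho_i$ wherever $\rho_j\ge\rho_i$, and symmetrically. Hence, for $s,s'>0$ different from $n$ with $s+s'>n$,
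\begin{equation}\label{basic}
\int\rho_i^{-s}\rho_j^{-s'}\lesssim d^{n-s-s'}+\mu_i^{n-s}d^{-s'}+\mu_j^{n-s'}d^{-s}.
\end{equation}
Taking $(s,s')=(n-2,n-2)$ and $(n+2,n-2)$ gives the integrals in \eqref{I1}. The remaining inequality there follows from $\ve\le\min(\mu_i/\mu_j,\mu_j/\mu_i)$ and $D-2\ge\frac12$.

$\bullet$ \emph{Proof of \eqref{I2}.} By the concavity of $s^{p-1}$,
\[
\Psi_i\le\sum_{j\ne i}w_{ij},\qquad w_{ij}=\min(U_i^{p-1}U_j,\ U_iU_j^{p-1}).
\]
The two products have decay exponents $(4,n-2)$ and $(n-2,4)$ in $(\rho_i,\rho_j)$. Since $4\le\frac{n+3}2\le n-2$, a weighted geometric mean gives
\[
w_{ij}\lesssim\mu_i^{\frac{n+3}4}\mu_j^{\frac{n+1}4}\rho_i^{-\frac{n+3}2}\rho_j^{-\frac{n+1}2}.
\]
By \eqref{basic},
\[
\|w_{ij}\|_{\frac{2n}{n+2}}\lesssim\ve^{\frac{n+1}4},\qquad
\|w_{ij}\|_{\frac{2n}{n+4}}\lesssim\mu_i^{\frac{n+3}4}\mu_j^{\frac{n+1}4}d^{-\frac n2}\le\mu_i\ve^{\frac{n-1}4}.
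\]
Also $\|w_{ij}\|_2^2\le\int U_i^pU_j^p\lesssim(\mu_i^{-2}+\mu_j^{-2})\ve^{D+2}$. As $D+\frac12=\frac{n-1}2$, these bounds imply \eqref{I2}.

$\bullet$ \emph{Proof of \eqref{I3}.} We have $0\le E_i\le\sum w_{jj'}$, summed over distinct $j,j'$ different from $i$. Moreover,
\[
w_{jj'}\le(U_j+U_{j'})V_{jj'},\qquad V_{jj'}=(U_jU_{j'})^{\frac{p-1}2}\approx\mu_j\mu_{j'}\rho_j^{-2}\rho_{j'}^{-2},
\]
and
\[
V_{jj'}\lesssim\mu_j\mu_{j'}\sum_{\iota\in\{j,j'\}}\mu_\iota^{-1/2}|x-\xi_\iota|^{-3/2}(d_{jj'}+|x-\xi_\iota|)^{-2}.
\]
The Newtonian potential of each summand is largest at $\xi_\iota$. Since $d_{jj'}/\mu_\iota\le\ve_{jj'}^{-1}$,
\[
\sup_{x'}\int|x-x'|^{2-n}V_{jj'}(x)\,dx\lesssim\sum_\iota\ve_{jj'}(d_{jj'}/\mu_\iota)^{1/2}\lesssim\ve_{jj'}^{1/2}.
\]
Finally $U_iU_j\lesssim\ve_{ij}^D(\rho_i^{2-n}+\rho_j^{2-n})$. So $\int U_iU_jV_{jj'}\lesssim\ve_{ij}^D\Phi$, which gives \eqref{I3}.

$\bullet$ \emph{Proof of \eqref{I4}.} For $A,B\ge0$ we have
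\[
|(A+B)^p-A^p-B^p-pA^{p-1}B|\lesssim\min(B^p,A^{p-1}B).
\]
Take $A=U_i$ and $B=\sum_{j\ne i}U_j$. A weighted geometric mean and \eqref{basic} with $(s,s')=(n+1,n-1)$ give
\[
\int\Big|\Psi-E_i-pU_i^{p-1}\sum_{j\ne i}U_j\Big|U_i\lesssim\sum_{j\ne i}\int\min(U_iU_j^p,U_i^pU_j)\lesssim\sum_{j\ne i}\ve_{ij}^{D+\frac12}.
\]
We claim that
\begin{equation}\label{mainterm}
\int pU_i^{p-1}Z_i^\gamma U_j=U(0)\,\ve^D\int pU^{p-1}Z^\gamma+O(\ve^D\mu_i/d).
\end{equation}
If $\mu_i\ge d/4$, this follows from \eqref{I1}. Otherwise, on $|x-\xi_i|\le d/4$ we have $U_j=U(0)\mu_j^Dd^{-2D}(1+O(\rho_i/d))$, and $\int U_i^p\rho_i\lesssim\mu_i^{D+1}$. On the complement,
\[
\int_{|x-\xi_i|>d/4}U_i^p\big(U_j+\mu_j^Dd^{-2D}\big)\lesssim\ve^D(\mu_i/d)^2 .
\]
This proves \eqref{mainterm}. To conclude, note that $\int pU^{p-1}Z^\gamma=-\delta_{\gamma0}D\int U^p$, and
\[
\frac{\ve^D}{\mu_id}\le\frac{\ve^{D+1/2}}{\min(\mu_i,\mu_j)^2}\le\cR .\qedhere
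\]
\end{proof}

\section{A pointwise estimate}

We use the standard small-norm regularity estimate, which follows from the Brezis--Kato argument and Moser iteration. Suppose that $|h_t-\Delta h|\le M(|h|+|h|^p)+\theta$ in $B_1\times(-1,0]$, and $\sup_t\|h\|_{L^{p+1}(B_1)}\le\theta$. If $\theta$ is small in terms of $M$, then $|h(0,0)|\le C_M\theta$.

\begin{lemma}\label{lem:point}
If an ancient solution satisfies $\|u-W_\cC\|\lesssim|t|^{-\epsilon}$ as $t\to-\infty$, then $|u-W_\cC|\le|t|^{-\epsilon'}W_\cC$ for some $\epsilon'>0$ and all very negative $t$.
\end{lemma}

\begin{proof}
Write $W=W_\cC=\sum_iW_i$, where $W_0=U$, $W_{l,j}=U_{\mu_{l,j},q_l}$, and now $\mu_0=1$, $\mu_{l,j}=\beta_{l,j}|t|^{-\alpha_j}$. Put $h=u-W$ and $\Psi=W^p-\sum W_i^p$. Then
\begin{equation}\label{heq}
|h_t-\Delta h|\le C_0W^{p-1}|h|+C_0|h|^p+\Psi+|W_t| .
\end{equation}

$\bullet$ \emph{A barrier.} Let $\Theta$ be the radial decaying solution of $-\Delta\Theta=(|y|+|y|^{-1})U^p$. The right side is $O(|y|^{-n-1})$ at infinity, so $\Theta\approx U$ and $|y\cdot\nabla\Theta|\lesssim U$. With $\Sigma=\{0,q_1,\dots,q_m\}$, set
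\[
H=\sum_{q\in\Sigma}\Theta_{1,q}+\sum_{l,j}\Theta_{\mu_{l,j},q_l},\qquad\varrho_0=\operatorname{dist}(x,\Sigma),\qquad\varrho_{l,j}=\frac{|x-q_l|}{\mu_{l,j}} .
\]
At each point let $\varrho=\varrho_i+\varrho_i^{-1}$, where $i$ is the first index for which $W_i$ is largest. Then
\[
H\approx W,\qquad-\Delta H\gtrsim\varrho W^p .
\]

$\bullet$ \emph{The source terms.} The scales in a tower are separated by powers of $|t|$, and the points $q_l$ are distinct. So, after decreasing $\epsilon$, we have $W_{i'}\le|t|^{-\epsilon}W_i$ for all $i'\ne i$ wherever $|t|^{-\epsilon}\le\varrho_i\le|t|^\epsilon$. Treating the cases $\varrho\le|t|^\epsilon$ and $\varrho>|t|^\epsilon$ separately, we get $\Psi\lesssim|t|^{-\epsilon}\varrho W^p$.

Next, $W_{l,j}\lesssim W^p$ for $|x-q_l|\le1$, and $W_{l,j}\lesssim|t|^{-\epsilon}U$ for $|x-q_l|\ge1$. Hence
\[
|W_t|+|H_t|\lesssim|t|^{-1}\sum_{l,j}W_{l,j}\lesssim|t|^{-1}\big(W^p+|t|^{-\epsilon}W\big).
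\]

Fix a large $R$. Near a point with $\varrho\le R$, on a parabolic cylinder of radius $\mu_i/(2R)$, we have $W\approx\mu_i^{-D}$ and $\Psi+|W_t|\lesssim|t|^{-\epsilon}\mu_i^{-D-2}$, with constants depending on $R$. The regularity estimate gives $|h|\le C_R|t|^{-\epsilon}W$ on $\{\varrho\le R\}$.

$\bullet$ \emph{Comparison.} Put $V=C_0W^{p-1}\mathbf 1_{\{\varrho>R\}}$. Choose $R$ so large that $VH\le-\frac12\Delta H$ and $\|V\|_{n/2}$ is uniformly small. By \eqref{heq} and Kato's inequality,
\[
(\partial_t-\Delta)|h|\le V|h|+C_0|h|^p+C|t|^{-\epsilon}\big(-\Delta H+|t|^{-1}H\big).
\]
The function $\bar h=|t|^{-\epsilon/2}H$ satisfies the reverse inequality for very negative $t$. Indeed,
\[
(\partial_t-\Delta)\bar h=|t|^{-\epsilon/2}\big(-\Delta H+\tfrac\epsilon2|t|^{-1}H+H_t\big),\qquad\bar h^p\lesssim|t|^{-p\epsilon/2}(-\Delta H).
\]
So $w=(|h|-\bar h)_+$ satisfies $(\partial_t-\Delta)w\le(V+pC_0|h|^{p-1})w$, and this potential is small in $L^{n/2}$. Testing with $w^p$ and using the Sobolev inequality shows that $\|w\|_{p+1}$ is nonincreasing. Since $\|w\|_{p+1}\le\|h\|_{p+1}\to0$ as $t\to-\infty$, we conclude that $w=0$.
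\end{proof}

\end{document}
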